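# The pseudo-loop lemma for all ω-categorical structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brunar, Pinsker and Schöbi proved a pseudo-loop lemma for smooth digraphs that are pp-interpretable in temporal or phylogeny constraint languages. We prove it for every ω-categorical model-complete core. We also show that every ω-categorical smooth digraph of algebraic length 1 and finite chromatic number pp-constructs all finite structures. Finally, every ω-categorical structure that does not pp-construct all finite structures has a 4-ary pseudo-Siggers polymorphism and a pseudo-Olšák polymorphism.

## 1. Introduction

Structures are relational and countable. A permutation group is *oligomorphic* if it has finitely many orbits on $m$-tuples for each $m$. A structure is *ω-categorical* if its automorphism group is oligomorphic. Following [11], it is *omni-expressive* if it pp-constructs every finite structure. Its CSP is then NP-hard.

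A digraph is *smooth* if every vertex has an in-neighbour and an out-neighbour. The *algebraic length* of a walk is the number of forward arcs minus the number of backward arcs. A digraph has *algebraic length 1* if some closed walk does. If a group $\Omega$ acts on a digraph $G$, then $G/\Omega$ is the quotient digraph on the vertex orbits, and its loops are called *pseudo-loops*. A *finite proper colouring* uses finitely many colours and has no monochromatic arc. In particular, a digraph with a loop has no such colouring.

### Previous results

Barto, Kozik and Niven [3] proved that a finite smooth digraph of algebraic length 1 has a loop or is omni-expressive. The strongest extensions known to us are the following.

- **Undirected graphs.** Barto and Pinsker [5] proved a pseudo-loop lemma for ω-categorical undirected graphs containing a triangle, and deduced the 6-ary pseudo-Siggers identity. Barto, Bodor, Kozik, Mottet and Pinsker [2] extended it to non-bipartite undirected graphs. They also treated finite digraphs whose quotient has algebraic length 1.
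- **Conservative digraphs.** Brunar, Kozik, Nagy and Pinsker [10] showed that a smooth digraph of algebraic length 1 without pseudo-loops modulo an oligomorphic group becomes omni-expressive once all unions of two vertex orbits are added as relations. They ask whether single orbits suffice, and whether algebraic length 1 is needed only in the quotient [10, §1.4].
- **Two classified families.** Brunar, Pinsker and Schöbi [11, Theorem 2.1] considered smooth digraphs $G$ pp-interpretable in a temporal or phylogeny language that is not omni-expressive. They obtain a pseudo-loop when $G/\Omega$ has algebraic length 1, where $\Omega$ is the automorphism group of the base structure. They deduce 4-ary pseudo-Siggers polymorphisms for these languages. Their proof relies on the classifications of the two families.

Whether 4-ary pseudo-Siggers and pseudo-Olšák polymorphisms exist in general was open; see [7, Question 22] and [10, 11]. The absence of pseudo-Olšák polymorphisms was known to imply NP-hardness [21]. The hardness of approximate graph colouring [14] gives NP-hardness for finitely colourable graphs containing a triangle. Neither hardness result provides a pp-construction.

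### New results

An ω-categorical structure is a *model-complete core* if each endomorphism agrees with an automorphism on every finite set. If $G$ is pp-interpretable in $\mathbb A$, then the endomorphisms of $\mathbb A$ act on $G$.

**Theorem A.** *Let $\mathbb A$ be ω-categorical and not omni-expressive, and let $G$ be a smooth digraph pp-interpretable in $\mathbb A$.*

1. *If $G$ has algebraic length 1, then $G$ has no finite proper colouring.*
2. *Let $\Omega\le\operatorname{Aut}(\mathbb A)$ be oligomorphic, and let $G/\Omega$ have algebraic length 1. Suppose that $\mathbb A$ is a model-complete core, or that its endomorphisms preserve each $\Omega$-orbit of vertices of $G$. Then $G/\Omega$ has a loop.*

Every temporal language has a constant endomorphism or is a model-complete core [8]. A constant endomorphism gives a loop in $G$. Thus part 2 contains [11, Theorem 2.1] for all temporal languages and for all phylogeny languages that are model-complete cores. Section 9 shows that some hypothesis on endomorphisms is necessary, even for phylogeny languages.

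Applying Theorem A to a digraph, or to its expansion by vertex orbits, answers both questions of [10].

**Corollary B.** *Let $G$ be an ω-categorical smooth digraph.*

1. *If $G$ has algebraic length 1 and a finite proper colouring, then $G$ itself is omni-expressive.*
2. *If $\Omega\le\operatorname{Aut}(G)$ is oligomorphic and $G/\Omega$ is loopless of algebraic length 1, then $G$ expanded by its vertex orbits is omni-expressive.*

The next theorem needs no core hypothesis. Its first part extends [11, Corollary 2.2] to all ω-categorical structures.

**Theorem C.** *Let $\mathbb A$ be ω-categorical and not omni-expressive.*

1. *For every finite smooth digraph of algebraic length 1, with arcs $(i_1,j_1),\dots,(i_m,j_m)$, there are a polymorphism $s$ and endomorphisms $e_1,e_2$ of $\mathbb A$ satisfying*
$$e_1s(x_{i_1},\dots,x_{i_m})=e_2s(x_{j_1},\dots,x_{j_m}).$$
*This includes the 4-ary pseudo-Siggers identity $e_1s(x,y,z,x)=e_2s(y,x,y,z)$.*
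2. *There are a polymorphism $s$ and endomorphisms $e_1,e_2,e_3$ satisfying the pseudo-version of Olšák's identities* [22]*:*
$$e_1s(x,x,y,y,y,x)=e_2s(x,y,x,y,x,y)=e_3s(y,x,x,x,y,y).$$

### Method and credits

Lying in the same orbit is not preserved by polymorphisms, so pseudo-identities do not compose well. We therefore prove that Olšák's identities hold modulo *every* finite colouring (Section 3). This statement can be iterated (Section 4). The iteration produces constraints whose fibre size does not depend on the number of colours, and an influence theorem then gives a monochromatic arc (Sections 5 and 6). Section 7 reduces smooth digraphs to this situation.

Several tools come from the theory of promise CSPs. The colour-avoiding sets and the Kneser argument follow Dinur, Regev and Smyth [13] and Wrochna [23]. The use of influences follows Dinur, Mossel and Regev [12] and Guruswami and Sandeep [15]. The arc-digraph argument goes back to Harner and Entringer [17] and was used for promise CSPs in [19]. Lemma 5 is a version of Krieger's marker lemma [18]. Twisting a digraph by an automorphism appears in [2].

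## 2. Preliminaries

We write $[n]=\{1,\dots,n\}$. For a binary relation $E$, the relation $E^n$ is its $n$-fold composition.

An operation *of arity $X$*, for a finite nonempty set $X$, is a map $f:V^X\to V$. For $\pi:X\to Y$, the *minor* $f^\pi$ is given by $f^\pi(y)=f(y\circ\pi)$. We call $f$ *idempotent on $F$* if $f(a,\dots,a)=a$ for all $a\in F$. Two operations agree *on $F$* if they agree on all inputs with entries in $F$.

For $g$ of arity $Y$ and $f$ of arity $X$, the *star product* has arity $Y\times X$ and is given by
$$(g*f)(x)=g\big((f(x(y,\cdot)))_{y\in Y}\big).$$
It is associative, and $(g*f)^{\rho\times\pi}=g^\rho*f^\pi$.

Put $\mathbf 2=\{0,1\}$ and $O=\mathbf 2^3\setminus\{000,111\}$. Let $\pi_1,\pi_2,\pi_3:O\to\mathbf 2$ be the coordinate maps. Olšák's identities say that $s^{\pi_1}=s^{\pi_2}=s^{\pi_3}$.

Besides Ramsey's theorem, we use the following published results.

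**(F1)** [9] A nonempty relation is pp-definable in an ω-categorical structure if and only if all polymorphisms preserve it.

**(F2)** [6] Every ω-categorical structure is homomorphically equivalent to an ω-categorical (possibly finite) model-complete core.

**(F3)** [4] Let $\mathbb B$ be ω-categorical and $F\subseteq B$ finite. Suppose that each $n$-ary polymorphism $f$ is assigned an index $\sigma(f)\in[n]$, depending only on $f|_{F^n}$, so that always $\sigma(f^\pi)=\pi(\sigma(f))$. Then $\mathbb B$ is omni-expressive. Moreover, omni-expressivity is invariant under homomorphic equivalence.

**(F4)** [20] For $n\ge 2k\ge2$, the disjointness graph on the $k$-subsets of an $n$-set has chromatic number $n-2k+2$.

**(F5)** (Haight [16], in the form of [1, Corollary 4.2].) For every $\kappa\ge1$ there are $q$ and $\Lambda_0\subseteq\mathbb Z_q$ such that $\Lambda_0-\Lambda_0=\mathbb Z_q$ and no sum of exactly $\kappa$ elements of $\Lambda_0$ is zero. Repeated summands are allowed.

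For the last result, give a finite set $\Sigma$ the uniform measure. Choose an orthonormal basis of real functions on $\Sigma$ containing the constant $1$, and expand $f:\Sigma^Y\to[0,1]$ in the product basis. The *influence* $I_y^{\le m}(f)$ is the sum of the squared coefficients of those basis functions that depend on coordinate $y$ and on at most $m$ coordinates in total. It is independent of the chosen basis, and $\sum_y I_y^{\le m}(f)\le m$.

**(F6)** [12, Theorem 3.1] Let $T$ be a symmetric stochastic matrix on $\Sigma$ whose eigenvalues on the functions of mean zero have absolute value less than 1. For each $\varepsilon>0$ there are $\delta>0$ and $m$ with the following property. If $f,g:\Sigma^Y\to[0,1]$ have means at least $\varepsilon$ and $\min(I_y^{\le m}(f),I_y^{\le m}(g))<\delta$ for all $y\in Y$, then $\langle f,T^{\otimes Y}g\rangle>0$.

The cited theorem gives a Gaussian lower bound for this inner product. We need only its positivity.

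### Local nontriviality

Let $\mathcal C$ be a clone on $V$, and let $F\subseteq V$ be finite. An *obstruction over $F$* consists of

- finitely many operations $f_v\in\mathcal C$, of arities $X_v$, each idempotent on $F$, and
- finitely many triples $(v,\pi,v')$ with $f_v^\pi=f_{v'}$ on $F$,

such that no choice of elements $s_v\in X_v$ satisfies $\pi(s_v)=s_{v'}$ for all these triples. We call $\mathcal C$ *locally nontrivial* if it has an obstruction over every finite nonempty set.

This property passes to the coordinatewise action on an invariant subset of $V^m$. Indeed, for a finite set of tuples, take an obstruction over the set of their entries.

**Lemma 1.** *If $\mathbb B$ is an ω-categorical model-complete core that is not omni-expressive, then $\operatorname{Pol}(\mathbb B)$ is locally nontrivial.*

*Proof.* Suppose there is no obstruction over $F$. By compactness, there is an assignment $\sigma$ as in (F3), defined on the polymorphisms that are idempotent on $F$.

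For an arbitrary polymorphism $f$, the map $a\mapsto f(a,\dots,a)$ on $F$ extends to an automorphism $\beta_f$. Choose $\beta_f$ to depend only on this map, so that $\beta_{f^\pi}=\beta_f$. Then $f\mapsto\sigma(\beta_f^{-1}f)$ satisfies the hypothesis of (F3), a contradiction. ∎

## 3. Olšák's identities modulo any finite colouring

**Proposition 2.** *Let $\mathcal C$ be a locally nontrivial clone on $V$, let $F\subseteq V$ be finite and nonempty, and let $K\ge1$. There is a finite set $\mathcal O(F,K)\subseteq\mathcal C$ of operations of arity $O$, all idempotent on $F$, with the following property. For every $K$-colouring $\chi$ of the maps $F^{\mathbf 2}\to V$, there is $o\in\mathcal O(F,K)$ such that the restrictions of $o^{\pi_1},o^{\pi_2},o^{\pi_3}$ have the same colour.*

*Proof.* The space of colourings is compact, and each $o$ works for an open set of colourings. It therefore suffices to find one $o$ for each $\chi$. Suppose that $\chi$, with colour set $[K]$, admits none. All operations below belong to $\mathcal C$.

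**Avoiding tuples.** Let $f$ have arity $X$ and be idempotent on $F$. For $S\subseteq X$, let $\chi_f(S)$ be the colour of the restriction of $f^{1_S}$, where $1_S:X\to\mathbf 2$ is the indicator function. Then:

> (3.1) No three subsets of $X$ with empty intersection and union $X$ have the same $\chi_f$-colour.

Otherwise their indicators would define a map $\pi:X\to O$, and $o=f^\pi$ would work.

For $C\subseteq[K]$ and $d\ge1$, let $\mathcal A_{d,C}(f)$ be the set of $u\in X^d$ such that $\chi_f(S)\notin C$ whenever $S$ contains all entries of $u$. Since $\chi_{f^\pi}(S)=\chi_f(\pi^{-1}S)$, we have:

> (3.2) If $f^\pi=f'$ on $F$, then $\pi$ maps $\mathcal A_{d,C}(f)$ into $\mathcal A_{d,C}(f')$.

**Stages.** A *stage* is a pair $(f,H)$, where $f$ has some arity $X$ and is idempotent on $F$, and $H\supseteq f(F^X)$ is finite. A *refinement* of it is a stage $(g*f,H')$, where $g$ has some arity $Y$ and is idempotent on $H$, and $H'\supseteq g(H^Y)$.

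Refinement is reflexive and transitive. The minor of $g*f$ along the projection $Y\times X\to X$ equals $f$ on $F$. By (3.2), if $\mathcal A_{d,C}$ is empty at a stage, it is empty at all refinements of that stage.

Call $C$ *forced* if there are $d$ and a stage such that $\mathcal A_{d,C}$ is nonempty at all its refinements. The empty set is forced. The set $[K]$ is not, as $S=X$ shows. Fix a maximal forced set $C$, with a witnessing $d$ and stage, and put $d'=K+(K+1)d$.

By maximality, for each $i\notin C$ every stage has a refinement at which $\mathcal A_{d',C\cup\{i\}}$ is empty. After finitely many refinements of the witnessing stage, we reach a stage all of whose refinements satisfy
$$\mathcal A_{d,C}\ne\varnothing,\qquad \mathcal A_{d',C\cup\{i\}}=\varnothing\quad\text{for all } i\in[K]\setminus C.\tag{3.3}$$
From now on we consider only refinements of this stage, and write $\mathcal A=\mathcal A_{d,C}$.

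**Claim.** *At some refinement, $\mathcal A$ contains $K+1$ tuples whose sets of entries are pairwise disjoint.*

Consider a stage $(f,H)$ together with a map $\tau:X\to T$ into a finite set. Call $z\in T^d$ *persistent* if, for every $g$ idempotent on $H$, it is the image of a member of $\mathcal A(g*f)$ under $Y\times X\to X\to T$.

We maintain a stage, a map $\tau$, and persistent tuples $z^0,\dots,z^K$. Initially $|T|=1$, and the unique tuple is persistent by (3.3). Given $a\ne b$ and $i,j\in[d]$, we show how to arrange $z^a_i\ne z^b_j$ while keeping all inequalities between entries obtained so far.

Take an obstruction $(f_v)$ over $H$, and put $H_1=\bigcup_v f_v(H^{X_v})\supseteq H$. For $g$ idempotent on $H_1$, let $\mathcal B_v(g)\subseteq(X_v\times T)^d$ be the image of $\mathcal A(g*f_v*f)$ under
$$\tau_v:(y,s,x)\longmapsto(s,\tau(x)).$$
Choose such a $g$, of arity $Y$, minimising $\sum_v|\mathcal B_v(g)|$. Put $H_2=g(H_1^Y)\supseteq H_1$.

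If $g'$ is idempotent on $H_2$, then $g'*g$ is idempotent on $H_1$, and $\mathcal B_v(g'*g)\subseteq\mathcal B_v(g)$ for every $v$ by (3.2). By minimality, these inclusions are equalities. Hence every member of $\mathcal B_v(g)$ is persistent for the refinement $(g*f_v*f,H_2)$ and the map $\tau_v$.

Since $g*f_v$ is idempotent on $H$, each of $z^0,\dots,z^K$ has a lift in every $\mathcal B_v(g)$. Let $L_v\subseteq X_v$ be the nonempty set of $X_v$-components of the $i$-th entries of the lifts of $z^a$. For a triple $(v,\pi,v')$ of the obstruction, $g*f_v^\pi*f=g*f_{v'}*f$ on $F$. So $\pi(L_v)\subseteq L_{v'}$ by (3.2). By the definition of an obstruction, the sets $L_v$ cannot all be singletons.

Choose $v$ with $|L_v|\ge2$, and pass to its refinement and the map $\tau_v$. Lift all tuples other than $z^a$ arbitrarily to $\mathcal B_v(g)$. Then choose a lift of $z^a$ whose $i$-th entry differs from the $j$-th entry of the lift of $z^b$. Entries that were distinct remain distinct after lifting.

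After treating all $(a,b,i,j)$, the tuples have pairwise disjoint sets of entries. Persistence, with $g$ the unary identity, lifts them to $\mathcal A$ at the final stage. This proves the claim.

**The Kneser argument.** Let $f$, of arity $X$, be the operation at that stage, and let $U_0,\dots,U_K$ be the disjoint sets of entries. Put $X_0=X\setminus\bigcup_jU_j$. For $S\subseteq X_0$, the $K+1$ colours $\chi_f(S\cup U_j)$ lie outside $C$, and two of them coincide. Let $\lambda(S)$ be such a repeated colour.

There are disjoint $S,S'\subseteq X_0$ with $\lambda(S)=\lambda(S')$ and $|X_0\setminus(S\cup S')|\le K$. If $|X_0|\le K$, take both sets empty. Otherwise apply (F4) with $k=\lceil(|X_0|-K)/2\rceil$, for which $|X_0|-2k\in\{K-1,K\}$.

Put $i=\lambda(S)\notin C$. As this colour is repeated, there are $j\ne j'$ such that the disjoint sets $S\cup U_j$ and $S'\cup U_{j'}$ both have colour $i$.

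The set $U=X\setminus(S\cup S')$ has at most $d'$ elements. By (3.1), no superset of $U$ has colour $i$. Since $U\supseteq U_0$, no superset of $U$ has a colour in $C$. Listing $U$ with repetitions gives a member of $\mathcal A_{d',C\cup\{i\}}(f)$, contradicting (3.3). ∎

## 4. Colourings indexed by words

Sections 4, 6 and 7 use the following setting.

> **(S)** $\mathcal C$ is a locally nontrivial clone on $V$ that preserves $E\subseteq V^2$, and $\alpha$ is a permutation of $V$ with $\alpha,\alpha^{-1}\in\mathcal C$.

Put $E_\alpha=\{(x,y):(x,\alpha y)\in E\}$. A colouring $c$ of $V$ is *$\alpha$-invariant* if $c\circ\alpha=c$.

Consider words in the letters $\mathsf b_r,\mathsf o_r$ $(r\in\mathbb Z)$. For a word $w$, let $X_w$ be the product with a factor $\mathbf 2$ for each letter $\mathsf b_r$ and a factor $O$ for each letter $\mathsf o_r$. Let $w^+$ be obtained by increasing every subscript by 1. Thus $X_{w^+}=X_w$.

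A *reduction* from $w$ to $w'$ is a map $X_w\to X_{w'}$ composed of steps of two kinds:

- delete a letter, and forget its coordinate;
- replace a letter $\mathsf o_r$ by $\mathsf b_r$, and apply one of $\pi_1,\pi_2,\pi_3$ to its coordinate.

A word is *$R$-bounded* if it has length at most $R$ and all its subscripts lie in $[-R,R]$.

**Lemma 3.** *Assume* (S)*, and let $c:V\to[N]$ be an $\alpha$-invariant proper colouring of $(V,E)$. For every finite nonempty $F\subseteq V$ and every $R$, there are maps $c_w:F^{X_w}\to[N]$, indexed by the $R$-bounded words, such that:*

- **(W1)** *$c_w(x\circ\rho)=c_{w'}(x)$ for every reduction $\rho$ from $w$ to $w'$ and every $x\in F^{X_{w'}}$;*
- **(W2)** *$c_w(x)\ne c_{w^+}(y)$ whenever $w,w^+$ are $R$-bounded and $(x(u),y(u))\in E_\alpha$ for all $u\in X_w$.*

*Proof.* Write $f^{[r]}(x)=\alpha^{-r}f(\alpha^r\circ x)$. This conjugation commutes with minors and star products. Let $M$ be large in terms of $N$, $|F|$ and $R$, as specified below.

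A *placed word* is an $R$-bounded word whose letters are assigned levels in $[M]$, strictly decreasing from left to right. Suppose operations $o_1,\dots,o_M$ of arity $O$ are given. At level $l$, interpret $\mathsf o_r$ as $o_l^{[r]}$ and $\mathsf b_r$ as $(o_l^{\pi_1})^{[r]}$. A placed word $\mathbf w$ then denotes the star product $f_{\mathbf w}$ of its letters, with the highest level outermost. The empty product is the identity.

*Candidates, chosen upwards.* Put $F_1=F$. For $l=1,\dots,M$ define
$$F_l^*=\bigcup_{|r|\le R}\alpha^rF_l,\qquad m_l=(4R+3)^M\,|F|^{6^M}\prod_{j<l}|\mathcal O_j|,$$
$$\mathcal O_l=\mathcal O(F_l^*,N^{m_l}),\qquad F_{l+1}=\bigcup_{o\in\mathcal O_l,\ |r|\le R}o^{[r]}(F_l^O).$$
Each $o^{[r]}$ in the last union is idempotent on $F_l$, so $F_l\subseteq F_{l+1}$. For any choice of the $o_j\in\mathcal O_j$, when a placed word is evaluated on inputs from $F$, all values fed to level $l$ lie in $F_l$.

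*Operations, chosen downwards.* Suppose $o_M,\dots,o_{l+1}$ have been chosen. A *test* consists of a member of $\prod_{j<l}\mathcal O_j$, a placed word with some letter $\mathsf b_r$ at level $l$, and an input for that word with entries in $F$. There are at most $m_l$ tests.

For a map $h:(F_l^*)^{\mathbf 2}\to V$, the *outcome* of a test is the $c$-colour of the value obtained when $h^{[r]}$ is used at level $l$. Colour $h$ by its list of outcomes. By Proposition 2, we can choose $o_l\in\mathcal O_l$ so that $o_l^{\pi_1},o_l^{\pi_2},o_l^{\pi_3}$ have the same outcomes in all tests.

With these choices, let $c_{\mathbf w}$ be the restriction of $c\circ f_{\mathbf w}$ to inputs from $F$. Then (W1) holds for placed words, provided that the surviving letters keep their levels. For a deletion at level $l$, this follows from idempotence on $F_l$. For a replacement, it follows from the choice of $o_l$.

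Property (W2) also holds when $w$ and $w^+$ are placed on the same levels. Indeed, $f_{\mathbf w}$ preserves $E$, so there is an arc from $f_{\mathbf w}(x)$ to $f_{\mathbf w}(\alpha\circ y)=\alpha f_{\mathbf w^+}(y)$, and $c$ is proper and $\alpha$-invariant.

*Forgetting the levels.* For each $\ell\le R$, colour each $\ell$-subset of $[M]$ by the family of maps $c_{\mathbf w}$ obtained by placing the $R$-bounded words of length $\ell$ on it. The number of possible colours depends only on $N$, $|F|$ and $R$. By Ramsey's theorem, $M$ can be fixed in advance so that some set of $R$ levels is homogeneous for all these colourings. Define $c_w$ using any placement within that set. ∎

## 5. A test digraph

**Lemma 4.** *For all $d\ge2$ and $L\ge1$ there is a finite smooth digraph $D$ with the following properties.*

1. *$D$ has no closed directed walk of length between $1$ and $L$.*
2. *For each $\varepsilon>0$ there is $Q$ such that the following holds. For every finite set $X$ and all $\mathcal S,\mathcal S'\subseteq D^X$ of density at least $\varepsilon$, there are $J,J'\subseteq X$ of size at most $Q$ with this property: if $p,p':X\to Y$ have all fibres of size $d$ and $p(J)\cap p'(J')=\varnothing$, then some $x\in\mathcal S$ and $x'\in\mathcal S'$ satisfy*
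$$x(u)\to x'(u')\quad\text{whenever } p(u)=p'(u').$$

*Proof.* Apply (F5) with $\kappa=d^2L!$. Let $\Lambda$ be the set of sums of $d^2$ elements of $\Lambda_0$. Define $D$ on $\mathbb Z_q$ by letting $a\to b$ if $b-a\in\Lambda$. This digraph is smooth. A closed directed walk of length $\ell\le L$, repeated $L!/\ell$ times, would express zero as a sum of $\kappa$ elements of $\Lambda_0$. This proves (1).

Any $d^2$ elements $g_i\in\mathbb Z_q$ can be translated simultaneously into $\Lambda$: write $g_i=\lambda_i-\lambda_i'$ with $\lambda_i,\lambda_i'\in\Lambda_0$, and add $\sum_j\lambda_j'$.

Call $a,b\in\mathbb Z_q^d$ *compatible* if $a_i+b_j\in\Lambda$ for all $i,j$. Let $\nu(a,b)$ count the $z\in\mathbb Z_q$ with $a_i+b_j+z\in\Lambda$ for all $i,j$. By the preceding paragraph, $\nu(a,b)\ge1$. Put
$$T(a,b)=\begin{cases}q^{1-d}/\nu(a,b)&\text{if $a,b$ are compatible,}\\0&\text{otherwise.}\end{cases}$$
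This matrix is symmetric. Each of the $q^{d-1}$ cosets of the subgroup of constant vectors contributes $q^{1-d}$ to each row sum, so $T$ is stochastic. Since $2d\le d^2$, any two vectors are compatible with a common constant vector. Thus $T^2$ has positive entries, and $T$ satisfies the hypothesis of (F6) by the Perron–Frobenius theorem.

Given $\varepsilon$, take $\delta$ and $m$ from (F6), and put $Q=\lceil d^2m/\delta\rceil$. Let $f$ and $g$ be the indicators of $-\mathcal S$ and $\mathcal S'$. Define
$$J=\{u:I_u^{\le dm}(f)\ge\delta/d\},\qquad J'=\{u:I_u^{\le dm}(g)\ge\delta/d\}.$$
Both sets have size at most $Q$.

Group the coordinates of $f$ by the fibres of $p$, and those of $g$ by the fibres of $p'$. This gives functions $\bar f,\bar g$ on $(\mathbb Z_q^d)^Y$. A product basis function that depends on at most $m$ groups depends on at most $dm$ coordinates. Hence
$$I_y^{\le m}(\bar f)\le\sum_{u\in p^{-1}(y)}I_u^{\le dm}(f),$$
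which is less than $\delta$ for $y\notin p(J)$. Likewise $I_y^{\le m}(\bar g)<\delta$ for $y\notin p'(J')$.

By (F6), $\langle\bar f,T^{\otimes Y}\bar g\rangle>0$. So there are $x\in\mathcal S$ and $x'\in\mathcal S'$ with $-x(u)+x'(u')\in\Lambda$ whenever $p(u)=p'(u')$. ∎

**Lemma 5.** *Let $D$ be a finite smooth digraph with no closed directed walk of length between $1$ and $L$. Let $H$ be a digraph with closed directed walks of every length greater than $L$ at a vertex $a$. Then there are $k$ and a map $\varphi$, from the directed walks of length $k$ in $D$ to the vertices of $H$, such that*
$$\varphi(x_0,\dots,x_k)\to\varphi(x_1,\dots,x_{k+1})$$
*for every directed walk $x_0,\dots,x_{k+1}$ in $D$.*

*Proof.* Enumerate the vertices of $D$ as $v_1,\dots,v_q$. Given a directed walk $(x_t)_{t\in\mathbb Z}$, mark integers in $q$ rounds. In round $i$, mark every $t$ with $x_t=v_i$ that is at distance greater than $L$ from all marks of earlier rounds.

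Two occurrences of one vertex are more than $L$ apart, so any two marks are more than $L$ apart. Every integer is within distance $L$ of a mark. Thus the gaps between consecutive marks have lengths in $[L+1,2L+1]$.

For each such length, fix a closed directed walk at $a$. Filling the gaps with these walks gives a directed walk $(y_t)_{t\in\mathbb Z}$ in $H$. The construction commutes with shifts, and $y_t$ depends only on $x_{t-h},\dots,x_{t+h}$, where $h=(q+2)L+1$.

Let $k=2h$, and let $\varphi$ be this local rule. Since $D$ is smooth, every finite directed walk extends to a bi-infinite one, so $\varphi$ is as required. ∎

## 6. The aperiodic case

**Theorem 6.** *Assume* (S)*. Suppose that some $a\in V$ satisfies $(a,\alpha^\ell a)\in E^\ell$ for all sufficiently large $\ell$. Then $(V,E)$ has no $\alpha$-invariant finite proper colouring.*

*Proof.* Suppose that $c:V\to[N]$ is such a colouring. If $(a_i)_{i=0}^\ell$ is a directed $E$-walk from $a$ to $\alpha^\ell a$, then $(\alpha^{-i}a_i)_{i=0}^\ell$ is a closed directed $E_\alpha$-walk. So, for some $L\ge1$, the digraph $(V,E_\alpha)$ has closed directed walks at $a$ of all lengths greater than $L$.

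**Step 1: parameters.** Make the following choices in order.

- Put $d=12\cdot6^3$, and take $D$ from Lemma 4.
- Take $k$ and $\varphi$ from Lemma 5 for $H=(V,E_\alpha)$. Let $F$ be the finite image of $\varphi$.
- Put $N_0=N$, $N_{i+1}=2^{N_i}$ and $N^*=N_k$.
- Take $Q$ from Lemma 4 for $\varepsilon=1/N^*$.
- Choose $n$ so that $[n-1]$ is partitioned into intervals $I_1<\dots<I_{N^*}$, each of size $2\cdot12^{2Q}+1$.
- Take the maps $c_w$ from Lemma 3 for $F$ and $R=3(n+k+1)$.

**Step 2: constraints.** Let $X=(\mathbf 2\times O)^n$. Write the entries of $u\in X$ as $u_i=(b_i,e_i)$. A *label* is a set $Z=\{j_1<j_2<j_3\}\subseteq[n-1]$. Define two maps from $X$ to $(\mathbf 2\times O)^{[n-1]\setminus Z}\times\mathbf 2^3$:
$$p_Z(u)=\Big((u_i)_{i\in[n-1]\setminus Z},\ \big(\pi_1(e_{j_1}),\pi_2(e_{j_2}),\pi_3(e_{j_3})\big)\Big),$$
$$p'_Z(u)=\Big((u_{i+1})_{i\in[n-1]\setminus Z},\ \big(b_{j_1+1},b_{j_2+1},b_{j_3+1}\big)\Big).$$
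Each map forgets one entry and applies a 6-to-1 map to three others. So all their fibres have size $d$. Write $u\rhd_Zu'$ if $p_Z(u)=p'_Z(u')$.

**Step 3: chains are described by words.** Call a sequence $\mathbf Z=(Z_1,\dots,Z_\ell)$ of labels *descending* if $\max Z_{s+1}<\min Z_s$ for all $s<\ell$. A *chain* for such a sequence is a tuple $(u^0,\dots,u^\ell)$ with $u^{s-1}\rhd_{Z_s}u^s$ for all $s\in[\ell]$.

Arrange the entries $u^s_i$ into diagonals, indexed by $r=i-s\in[1-\ell,n]$. Each condition defining a chain links two consecutive entries $u^{s-1}_j,u^s_{j+1}$ of one diagonal. If $j\notin Z_s$, the link says that these entries are equal. Otherwise call the link *special*.

Along a diagonal, $j$ increases with $s$, whereas the labels descend. So each diagonal has at most one special link. There are two cases.

- A diagonal $r$ without a special link has one arbitrary value $(b,e)$. Assign it the block $\mathsf b_r\mathsf o_r$.
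- Suppose diagonal $r$ has a special link, arising from the $t$-th element of a label. Its entries equal $(b,e)$ before the link and $(\pi_t(e),e')$ after it, with $(b,e,e')$ arbitrary. Assign it the block $\mathsf b_r\mathsf o_r\mathsf o_r$.

Let $w(\mathbf Z)$ be the concatenation of these blocks in increasing order of $r$. We have identified the set of chains for $\mathbf Z$ with $X_{w(\mathbf Z)}$. Under this identification, two facts hold for $\ell\ge1$.

*(a) Forgetting $u^\ell$ is a reduction from $w(\mathbf Z)$ to $w(Z_1,\dots,Z_{\ell-1})$.* It deletes the block of diagonal $1-\ell$, and the last letter of each of the three blocks made special by $Z_\ell$.

*(b) Forgetting $u^0$ is a reduction from $w(\mathbf Z)^+$ to $w(Z_2,\dots,Z_\ell)$.* Renumbering the remaining members of the chain increases each diagonal index by 1. The block of the old diagonal $n$ is deleted. On each block made special by $Z_1$, the map is $(b,e,e')\mapsto(\pi_t(e),e')$, which deletes the first letter and replaces the second. All other coordinates are unchanged.

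For $\ell\le k+1$, all words that occur here are $R$-bounded.

**Step 4: an auxiliary digraph.** Let $\mathcal D$ have vertex set $D^X\times\{0,\dots,N^*\}$. It has an arc with label $Z$ from $(x,h)$ to $(x',h')$ if $h'<h$, $Z\subseteq I_h$, and
$$x(u)\to x'(u')\text{ in }D\quad\text{whenever }u\rhd_Zu'.$$
Arcs with different labels count as different arcs. The labels along any directed walk form a descending sequence.

Let $P$ be a directed walk of length $k$ in $\mathcal D$, with label sequence $\mathbf Z$ and with first components $x_0,\dots,x_k$. For every chain for $\mathbf Z$, the sequence $x_0(u^0),\dots,x_k(u^k)$ is a directed walk in $D$. So we can define $x_P\in F^{X_{w(\mathbf Z)}}$ and a colour $\gamma(P)$ by
$$x_P(u^0,\dots,u^k)=\varphi\big(x_0(u^0),\dots,x_k(u^k)\big),\qquad\gamma(P)=c_{w(\mathbf Z)}(x_P).$$

Call a colouring of the directed walks of length $\ell$ *proper* if the initial and final length-$\ell$ subwalks of each directed walk of length $\ell+1$ get different colours. We claim that $\gamma$ is proper.

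Take a directed walk of length $k+1$, with word $w$ and with initial and final subwalks $P$ and $P'$. Let $\rho$ and $\rho'$ be the reductions in (a) and (b). By the defining property of $\varphi$, the maps $x_P\circ\rho$ and $x_{P'}\circ\rho'$ are pointwise $E_\alpha$-related. By (W1) and (W2),
$$\gamma(P)=c_w(x_P\circ\rho)\ne c_{w^+}(x_{P'}\circ\rho')=\gamma(P').$$

A proper colouring of the walks of length $\ell\ge1$ with $m$ colours yields one for length $\ell-1$ with $2^m$ colours. To see this, colour a walk by the set of colours of its extensions by one arc at the end. The colour of a walk of length $\ell$ belongs to the set assigned to its initial subwalk. By properness, it does not belong to the set assigned to its final subwalk.

Applying this $k$ times gives a proper colouring of the vertices of $\mathcal D$ with $N^*$ colours.

**Step 5: a monochromatic arc.** In each of the $N^*+1$ layers $D^X\times\{h\}$, choose a colour of density at least $1/N^*$. Two layers $h>h'$ have the same chosen colour. Let $\mathcal S,\mathcal S'\subseteq D^X$ be its classes in these layers, and take $J,J'$ from Lemma 4.

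For $j\in I_h$, the list
$$\big((u_j)_{u\in J},\ (u'_{j+1})_{u'\in J'}\big)$$
has at most $12^{2Q}$ possible values. Hence it is the same for three indices $j_1<j_2<j_3$ in $I_h$. Let $Z=\{j_1,j_2,j_3\}$.

For $u\in J$ we have $e_{j_1}=e_{j_2}=e_{j_3}\in O$. The last component of $p_Z(u)$ is this element of $O$, so it is a nonconstant triple. For $u'\in J'$, the last component of $p'_Z(u')$ is a constant triple. Therefore $p_Z(J)\cap p'_Z(J')=\varnothing$.

Lemma 4 now gives $x\in\mathcal S$ and $x'\in\mathcal S'$ with an arc from $(x,h)$ to $(x',h')$. This arc is monochromatic, a contradiction. ∎

## 7. Smooth digraphs

A smooth digraph may have no directed cycles at all. We create them by passing to a power indexed by a shift graph.

**Theorem 7.** *Assume* (S)*, and suppose that $\mathcal C$ contains an oligomorphic permutation group. Suppose there is a walk of algebraic length 1 from some $a$ to $\alpha a$, each arc of which lies on a bi-infinite directed walk. Then $(V,E)$ has no $\alpha$-invariant finite proper colouring.*

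*Proof.* Suppose that $c:V\to[N]$ is such a colouring. By oligomorphicity, the powers of $E$ form a finite semigroup. So there is $q\ge1$ with $E^{jq}=E^q$ for all $j\ge1$.

Let $S$ be the digraph whose vertices are the strictly increasing tuples $\mathbf s=(s_{-q},\dots,s_q)$ from $[M]$, with $\mathbf s\to\mathbf s'$ if $s'_i=s_{i+1}$ for $-q\le i<q$. By Ramsey's theorem, we can choose $M$ so that $S$ has no proper $N$-colouring.

Define a relation $\tilde E$ on $V^S$ by
$$(\Phi,\Psi)\in\tilde E\iff(\Phi(\mathbf s),\Psi(\mathbf s'))\in E\text{ for all arcs }\mathbf s\to\mathbf s'.$$
The coordinatewise action of $\mathcal C$ on $(V^S,\tilde E)$ again satisfies (S) and contains an oligomorphic group.

The finite colouring $\Phi\mapsto c\circ\Phi$ is $\alpha$-invariant. It is also proper: if $(\Phi,\Psi)\in\tilde E$ and $c\circ\Phi=c\circ\Psi$, then $c\circ\Phi$ properly colours $S$.

Write $\bar v\in V^S$ for the constant map with value $v$. The map $v\mapsto\bar v$ sends arcs to arcs.

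**Claim.** *Let $(a_i)_{i\in\mathbb Z}$ be a directed $E$-walk, and let $T\ge M$ be a multiple of $q$. Then there is a directed $\tilde E$-walk of length $T+q-1$ from $\bar a_0$ to $\bar a_{-1}$.*

For multiples $i<j$ of $q$ we have $(a_i,a_j)\in E^{j-i}=E^q$. Fix a directed walk $P_{i,j}(0),\dots,P_{i,j}(q)$ from $a_i$ to $a_j$. For a multiple $t$ of $q$ and $s\in[M]$, put
$$\eta(t,s)=\begin{cases}t&\text{if }s>t,\\t-T-q&\text{if }s\le t.\end{cases}$$
If $s'\ge s+q$, then $\eta(t,s)<\eta(t+q,s')$, because $s>t$ implies $s'>t+q$. So for $t\in\{0,q,\dots,T-q\}$ and $0\le i\le q$ we may define
$$\Phi_{t+i}(\mathbf s)=P_{\eta(t,s_{-i}),\ \eta(t+q,s_{q-i})}(i).$$
The definitions agree at multiples $t$ of $q$, where both give $\Phi_t(\mathbf s)=a_{\eta(t,s_0)}$.

If $\mathbf s\to\mathbf s'$ and $i<q$, then $s'_{-i-1}=s_{-i}$ and $s'_{q-i-1}=s_{q-i}$. Thus $\Phi_{t+i}(\mathbf s)$ and $\Phi_{t+i+1}(\mathbf s')$ are consecutive vertices of one of the fixed walks. Hence $\Phi_0,\dots,\Phi_T$ is a directed $\tilde E$-walk. It starts at $\bar a_0$ and ends at $\bar a_{-q}$. Continuing along constant maps for $q-1$ steps proves the claim.

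Now map the given walk from $a$ to $\alpha a$ into $V^S$, and replace each backward arc by a directed walk from the claim. This gives a directed $\tilde E$-walk from $\bar a$ to $\alpha\bar a$ whose length is congruent to 1 modulo $q$. Concatenating its images under powers of $\alpha$ gives, for each $\ell\ge1$, a directed walk from $\bar a$ to $\alpha^\ell\bar a$ of length congruent to $\ell$ modulo $q$.

The claim also gives closed directed walks at $\bar a$ whose lengths are all sufficiently large multiples of $q$. Therefore, for each $\ell\ge1$,
$$(\bar a,\alpha^\ell\bar a)\in\tilde E^{\,\ell+jq}\quad\text{for all sufficiently large }j.$$
Choose $q'\ge1$ with $\tilde E^{q'}=\tilde E^{2q'}$. For $\ell\ge q'$ and all $j\ge0$ we have $\tilde E^{\ell+jqq'}=\tilde E^\ell$. So $(\bar a,\alpha^\ell\bar a)\in\tilde E^\ell$ for all $\ell\ge q'$. This contradicts Theorem 6. ∎

## 8. Proofs of Theorems A and C

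By (F2), fix a model-complete core $\mathbb B$ and homomorphisms $\theta:\mathbb A\to\mathbb B$ and $\iota:\mathbb B\to\mathbb A$. If $\mathbb A$ is a model-complete core, take $\mathbb B=\mathbb A$ and the identity maps. By (F3) and Lemma 1, $\operatorname{Pol}(\mathbb B)$ is locally nontrivial.

### Proof of Theorem A

Suppose the conclusion fails. Then $G$ has a finite proper colouring $c$. In part 2, take $c$ to be the colouring by $\Omega$-orbits.

Let $\hat G$ be the preimage of $G$ under the interpretation. It is a smooth pp-definable digraph on a subset of some $A^m$. Pull $c$ back to $\hat G$. Every walk of $G$ with at least one arc lifts to $\hat G$, with arbitrarily prescribed lifts of its endpoints.

The formulas defining $\hat G$ define a digraph $(V,E)$ in $\mathbb B$. The maps $\theta$ and $\iota$ are homomorphisms between these two digraphs. So $c\circ\iota$ is a finite proper colouring of $(V,E)$, and the $\theta$-image of each arc of $\hat G$ lies on a bi-infinite directed walk. We apply Theorem 7 to the action of $\operatorname{Pol}(\mathbb B)$ on $V$.

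*Part 1.* Lift a closed walk of algebraic length 1 to a closed walk in $\hat G$, and apply $\theta$. This contradicts Theorem 7 with $\alpha=\mathrm{id}$.

*Part 2.* Fix a closed walk of algebraic length 1 in $G/\Omega$, based at an orbit $P$. It lifts to $G$ from any vertex of $P$. Consequently, every vertex $v$ of $\hat G$ with colour $P$ is joined to $\omega v$, for some $\omega\in\Omega$, by a walk of algebraic length 1. If $\mathbb A$ is a model-complete core, this contradicts Theorem 7 with $\alpha=\omega$.

Suppose instead that the endomorphisms of $\mathbb A$ preserve the colours. Take $v$ of colour $P$, and put $b=\theta v$. Then $\iota b$ has colour $P$, so there is a walk of algebraic length 1 from $\iota b$ to some $\omega\iota b$. Its image under $\theta$ joins $a=\theta\iota b$ to $\theta\omega\iota b$. Both $\theta\iota$ and $\theta\omega\iota$ are endomorphisms of $\mathbb B$, so both endpoints lie in the $\operatorname{Aut}(\mathbb B)$-orbit of $b$. The second endpoint is therefore $\alpha a$ for some $\alpha\in\operatorname{Aut}(\mathbb B)$.

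It remains to check that $c\circ\iota$ is $\alpha$-invariant. Given $x\in V$, choose $\beta\in\operatorname{Aut}(\mathbb B)$ with $\beta\theta\iota x=x$. The endomorphism $\iota\alpha\beta\theta$ of $\mathbb A$ sends $\iota x$ to $\iota\alpha x$, so these have the same colour. Again Theorem 7 is contradicted. ∎

### Proof of Theorem C

Both conditions have the form $e_1s^{\sigma_1}=\dots=e_rs^{\sigma_r}$ for surjections $\sigma_t:X\to Y$. In part 1, these are the tail and head maps from the arcs of the given digraph to its vertices. In part 2, they are $\pi_1,\pi_2,\pi_3$.

For finite nonempty $F\subseteq A$, consider the relation
$$R_F=\big\{(s^{\sigma_1}|_{F^Y},\dots,s^{\sigma_r}|_{F^Y}):s\in\operatorname{Pol}(\mathbb A)\text{ of arity }X\big\}$$
on the finite power $A^{F^Y}$. It is pp-definable by (F1). For each $x\in X$ it contains $(p_{\sigma_1(x)},\dots,p_{\sigma_r(x)})$, where $p_y:F^Y\to A$ is the $y$-th projection. We show that $R_F$ contains a tuple whose components lie in one $\operatorname{Aut}(\mathbb A)$-orbit.

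In part 1, the maps $\sigma_1,\sigma_2$ are surjective, so both projections of $R_F$ equal the set of restrictions of polymorphisms of arity $Y$. Thus $R_F$ is a smooth digraph on this set. It has algebraic length 1, since the given digraph maps to it. By Theorem A(1), its colouring by orbits is not proper.

In part 2, let $R'$ be defined in $\mathbb B$ by the same formula as $R_F$, and put $a_y=\theta p_y$ for $y\in\mathbf 2$. Then $(a_{\pi_1(e)},a_{\pi_2(e)},a_{\pi_3(e)})\in R'$ for all $e\in O$. Apply Proposition 2 to the action of $\operatorname{Pol}(\mathbb B)$ on $B^{F^Y}$ and the set $\{a_0,a_1\}$, colouring a binary map $h$ by the orbit of $\iota h(a_0,a_1)$. The resulting operation $o$ gives a tuple $(o^{\pi_t}(a_0,a_1))_{t\in[3]}\in R'$. Its image under $\iota$ is as required.

We finish with the usual compactness argument (cf. [5]). Oligomorphicity and König's lemma give the following fact. For any sequence of maps $\phi_n$ from a countable set to $A$, there are automorphisms $\gamma_n$ such that a subsequence of $(\gamma_n\phi_n)$ converges pointwise.

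Let $F_1\subseteq F_2\subseteq\cdots$ be finite sets exhausting $A$. Choose polymorphisms $s_n$ such that the restrictions of the minors $s_n^{\sigma_t}$ to $F_n^Y$ lie in one orbit. Applying the fact to $(s_n)$ gives a polymorphism $s$ with this property on every finite set.

Now choose automorphisms $\beta_{n,t}$ such that the operations $\beta_{n,t}s^{\sigma_t}$, for $t\in[r]$, agree on $F_n$. Apply the fact to the maps $(t,a)\mapsto\beta_{n,t}(a)$. The limit consists of endomorphisms $e_1,\dots,e_r$ with $e_1s^{\sigma_1}=\dots=e_rs^{\sigma_r}$. ∎

## 9. A hypothesis on endomorphisms is necessary

Theorem A(2) is false without a hypothesis on endomorphisms. The following example is a phylogeny language, so the phylogeny case of [11, Theorem 2.1] also needs such a hypothesis.

Let $(\mathbb L;|)$ be the homogeneous leaf structure of rooted binary trees, and let $\Omega$ be its automorphism group. For $x=(x_1,x_2,x_3,x_4)$, put $\sigma x=(x_2,x_3,x_4,x_1)$. Let $R(x,z,z')$ hold if its six entries are distinct and the tuples $(x,z)$ and $(\sigma x,z')$ lie in different $\Omega$-orbits. This relation is $\Omega$-invariant, so $\mathbb A=(\mathbb L;R)$ is a phylogeny language.

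An injective tuple $x$ lies in the same orbit as $\sigma x$ exactly when its tree has the balanced shape $x_1x_3|x_2x_4$. The structure $(\mathbb L;|)$ contains the leaves of an infinite caterpillar, in which no four leaves are balanced. On this set, $R$ consists of all injective 6-tuples. Any injection of $\mathbb L$ into this set is an endomorphism of $\mathbb A$. Thus $\mathbb A$ is homomorphically equivalent to a structure pp-definable in $(\mathbb N;\ne)$. As $(\mathbb N;\ne)$ is not omni-expressive (see [7]), neither is $\mathbb A$.

Let $G$ have the injective 5-tuples as vertices, with an arc $(x,z)\to(\sigma x,z')$ whenever $R(x,z,z')$ holds. This digraph is pp-definable in $\mathbb A$. A fifth leaf can be attached to a rooted binary tree with four leaves in seven ways, each realised by infinitely many elements of $\mathbb L$. Hence $G$ is smooth, and the seven orbits with $x_1x_3|x_2x_4$ form a complete graph in $G/\Omega$. So $G/\Omega$ has algebraic length 1. By the definition of $R$, it has no loop.
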